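\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\stmt}[2]{\par\medskip\noindent{\bf #1}\ {\sl #2}\par\medskip}
\newcommand{\pf}[1]{\par\smallskip\noindent{\bf #1}\ }
\newcommand{\qed}{\hfill$\blacksquare$\par\medskip}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\begin{document}

\begin{center}
{\Large\bf Best constants for bounded linear maps\\[3pt] between $C^*$-algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Plan}

\noindent Introduction\\
\S1. Bounded functions with prescribed coefficients.\\
\S2. The value of $K_k$.\\
\S3. Steinhaus and Rademacher series in non-commutative $L_1$.\\
\S4. Complements: bounded projections.

\section*{Introduction}

Consider two $C^*$-algebras $A\subset B(H)$ and $B$, and a bounded linear map $u\colon A\to B$. Haagerup and Pisier [HP] found a sequence of norms on families of operators for which $u$ always acts boundedly. These norms are defined as follows.

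Let $I_1,\dots,I_k$ be non-empty finite sets and let $a=(a_J)$ be a family in $A$ indexed by $I=I_1\times\dots\times I_k$. For $\alpha\subset[k]=\{1,\dots,k\}$ put $I_\alpha=\prod_{p\in\alpha}I_p$, a single point if $\alpha=\emptyset$. Since $I=I_{\alpha^c}\times I_\alpha$, the family $a$ is the matrix of an operator from $\ell_2(I_\alpha;H)$ to $\ell_2(I_{\alpha^c};H)$. We write $\|a\|_\alpha$ for the norm of this operator, and
\[ [a]_{(k)}=\max_{\alpha\subset[k]}\|a\|_\alpha . \]
In particular $\|a\|_\emptyset=\|\sum a_J^*a_J\|^{1/2}$ and $\|a\|_{[k]}=\|\sum a_Ja_J^*\|^{1/2}$ are the column and row norms. We abbreviate $(u(a_J))$ to $u(a)$.

\stmt{Theorem 0.1 {\rm([HP, Theorem 0.k])}.}{Let $K_k$ be the least constant such that
\[ [u(a)]_{(k)}\le K_k\|u\|\,[a]_{(k)} \tag{0.1}\]
for all $A$, $B$, $u$ and all families $a$ with $k$ indices. Then $K_k\le 2^{(3k/2)-1}$.}

The case $k=1$ goes back to Pisier [P1] and Haagerup [H2], and the examples of Haagerup and Itoh [HI] show that $K_1=\sqrt2$. For $k\ge2$ we know of no later improvement of the bound. Our main result determines all the remaining constants. We write $\|u\|_m$ for the norm of $\mathrm{id}\otimes u\colon M_m(A)\to M_m(B)$.

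\stmt{Theorem 0.2.}{We have $K_k=2$ for every $k\ge2$. Moreover, for all $k,m\ge1$,
\[ [u(a)]_{(k)}\le \Big(1+\frac1m\Big)\|u\|_m\,[a]_{(k)} . \tag{0.2}\]}

For the operator spaces $E_n^k$ of [HP], this means that $\|I_{E_n^k}\otimes u\|\le2\|u\|$ for all $n$ and $k$, and that $2$ is best possible.

Theorem 0.2 comes from a lifting theorem, proved in \S1, whose dual form is a Khintchine inequality. Let $\ep^p_j$ $(p\in[k],\ j\in I_p)$ be independent Steinhaus variables, that is, variables uniformly distributed on the unit circle. Put $\ep_J=\ep^1_{j_1}\cdots\ep^k_{j_k}$. For a family $\xi=(\xi_J)$ in $A^*$ let
\[ [\xi]^*_{(k)}=\sup\Big\{\Big|\sum\xi_J(a_J)\Big| : [a]_{(k)}\le1\Big\}. \]

\stmt{Theorem 0.3.}{For every $C^*$-algebra $A$, every $k\ge1$ and every family $\xi$ in $A^*$,
\[ 2^{-k/2}[\xi]^*_{(k)}\le \E\Big\|\sum\ep_J\xi_J\Big\|\le[\xi]^*_{(k)}. \]
For each $k$, the constant $2^{-k/2}$ is best possible.}

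The lower bound was obtained for $k=1$ by Lust-Piquard and Pisier [LPP], and for all $k$, with constant $2^{1-2k}$, in [HP, Theorem 3.5 and the remark after it]. Haagerup and Musat [HM] found the best constant for $k=1$ by truncating and iterating. Li and Shi [LS] recently adapted their method to the entries of a Haar unitary. We use the same scheme, but the result of [HM] cannot simply be applied $k$ times: after one step the coefficients lie in an operator space, where truncation is not available. Instead we truncate in all variables at once and write the remainder in a form which controls all $2^k$ norms.

For independent random signs $r_j$, Haagerup and Musat proved the case $k=1$ with constant $1/\sqrt3$ and left open whether this is sharp. It is not, as we show in \S3 by a different method. Trace class operators on $H$ are regarded as functionals on $B(H)$.

\stmt{Theorem 0.4.}{For all trace class operators $\xi_1,\dots,\xi_n$,
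\[ \frac1{\sqrt2}\,[\xi]^*_{(1)}\le\E\Big\|\sum r_j\xi_j\Big\|_1 , \]
and the constant is best possible.}

The scalar case is Szarek's inequality [S]. For products of $k\ge2$ signs we do not obtain the best constant; we only locate it between $3^{-k/2}$ and $2^{-k/2}$.

In [HP], the theory is applied to show that the free group factors are not complemented in $B(H)$. In \S4, the amplification behind (0.2) gives the general statement.

\stmt{Theorem 0.5.}{Let $N\subset M$ be von Neumann algebras. If there is a bounded linear projection from $M$ onto $N$, then there is a contractive one. In particular, a von Neumann algebra $N\subset B(H)$ is a complemented subspace of $B(H)$ if and only if it is injective.}

For completely bounded projections this is due to Christensen and Sinclair [CS1, CS2] and to Pisier [P3]. The bounded case is raised in [P2] and [P3]. It was known under additional hypotheses on $N$, for instance for properly infinite algebras [CS1], for II$_1$ factors with property $\Gamma$ [C], and, when $M=B(H)$, for II$_1$ factors with non-trivial fundamental group [CW]. Our contribution is the case of an arbitrary algebra of type II$_1$.

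\section*{\S1. Bounded functions with prescribed coefficients.}

We realize the $\ep^p_j$ as the coordinates of the torus $\Omega=\prod_p\mathbb T^{I_p}$. For continuous $F\colon\Omega\to A$, let $\widehat F$ be the family $(\E\,\bar\ep_JF)_{J\in I}$. Given numbers $\theta_1,\dots,\theta_k>0$, set
\[ \theta_\alpha=\prod_{p\in\alpha}\theta_p\quad(\theta_\emptyset=1),\qquad D=\prod_{p=1}^k(1+\theta_p^2)^{1/2}. \]

\stmt{Theorem 1.1.}{Suppose that $\|a\|_\alpha\le\theta_\alpha$ for all $\alpha\subset[k]$. Then there is a continuous $F\colon\Omega\to A$ with $\widehat F=a$ and $\|F\|_\infty\le D$.}

For $\ell\in I_\alpha$ put $\ep_\ell=\prod_{p\in\alpha}\ep^p_{\ell_p}$. By an {\it $\alpha$-pair\/} we mean two $H$-valued functions
\[ x=\sum_{\ell\in I_\alpha}\bar\ep_\ell\,x_\ell,\qquad y=\sum_{\ell\in I_{\alpha^c}}\ep_\ell\,y_\ell,\qquad\text{with }\ \sum\|x_\ell\|^2\le1,\quad\sum\|y_\ell\|^2\le1 . \]
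Inner products are linear in the first variable. Expanding $\E\langle Fx,y\rangle$ gives
\[ \|\widehat F\|_\alpha=\sup\big\{|\E\langle Fx,y\rangle| : (x,y)\text{ an $\alpha$-pair}\big\}. \tag{1.1}\]
Since $x$ and $y$ lie in the unit ball of $L_2(\Omega;H)$, it follows that
\[ \|\widehat F\|_\alpha\le\|F\|_\infty . \tag{1.2}\]

\stmt{Lemma 1.2.}{Let $X=\sum\ep_Ja_J$. For every $\alpha$-pair $(x,y)$,
\[ \E\|Xx\|^2\le\sum_{\beta\subset\alpha}\|a\|_\beta^2,\qquad \E\|X^*y\|^2\le\sum_{\beta\supset\alpha}\|a\|_\beta^2 . \]}

\pf{Proof.} Fix $p$. The functions $\ep^p_j\bar\ep^p_l$ with $j\ne l$, together with $1$, are orthonormal. Hence, for any vectors $v_{jl}\in H$,
\[ \E\Big\|\sum_{j,l}\ep^p_j\bar\ep^p_l\,v_{jl}\Big\|^2\le\Big\|\sum_jv_{jj}\Big\|^2+\sum_{j,l}\|v_{jl}\|^2 . \tag{1.3}\]
In $Xx=\sum_{J,\ell}\ep_J\bar\ep_\ell\,a_Jx_\ell$ we integrate one group of variables at a time, using Parseval's identity when $p\notin\alpha$ and (1.3) when $p\in\alpha$. Each use of (1.3) produces two terms. Let $\beta$ be the set of those $p$ at which the first term is taken. We obtain
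\[ \E\|Xx\|^2\le\sum_{\beta\subset\alpha}\ \sum_{l\in I_{\alpha\setminus\beta}}\ \sum_{i\in I_{\beta^c}}\Big\|\sum_{j\in I_\beta}a_{(i,j)}x_{(j,l)}\Big\|^2 . \]
For fixed $\beta$ and $l$, the sum over $i$ is at most $\|a\|_\beta^2\sum_j\|x_{(j,l)}\|^2$. Summing over $l$ gives the first inequality.

For the second, conjugate all the variables and apply the first to the family $a^*=(a_J^*)$ and the set $\alpha^c$, noting that $\|a^*\|_\beta=\|a\|_{\beta^c}$. \qed

\stmt{Lemma 1.3.}{Let $C>0$. Every $X\in A$ can be written $X=Z+XWX$, where $Z,W\in A$ depend continuously on $X$, $\|Z\|\le C$ and $\|W\|\le1/(4C)$.}

\pf{Proof.} Let $h(t)=0$ for $0\le t\le C$ and $h(t)=(t-C)/t^3$ for $t\ge C$. Put $W=h(|X|)X^*$ and $Z=X-XWX$. Then $WW^*=|X|^2h(|X|)^2$, and $t\,h(t)\le1/(4C)$ because $4C(t-C)\le t^2$. Also $Z=X(1-|X|^2h(|X|))$, so $|Z|=\min(|X|,C)$. \qed

\pf{Proof of Theorem 1.1.} Apply Lemma 1.3 with $C=D/2$ to $X=\sum\ep_Ja_J$ at each point of $\Omega$, and put $Y=XWX$. For an $\alpha$-pair $(x,y)$ we have $\langle Yx,y\rangle=\langle WXx,X^*y\rangle$. By the Cauchy--Schwarz inequality and Lemma 1.2,
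\[ |\E\langle Yx,y\rangle|\le\frac1{2D}\Big(\sum_{\beta\subset\alpha}\theta_\beta^2\Big)^{1/2}\Big(\sum_{\beta\supset\alpha}\theta_\beta^2\Big)^{1/2}. \]
The two sums equal $\prod_{p\in\alpha}(1+\theta_p^2)$ and $\theta_\alpha^2\prod_{p\notin\alpha}(1+\theta_p^2)$, so the right side is $\theta_\alpha/2$. By (1.1), the family $a'=2\widehat Y$ satisfies the same hypothesis as $a$, and
\[ a=\widehat Z+\tfrac12a',\qquad\|Z\|_\infty\le D/2 . \]
Repeating this with $a'$, and so on, we get continuous functions $Z_0,Z_1,\dots$ of norm at most $D/2$ with $a=\sum_{i\ge0}2^{-i}\widehat Z_i$. Take $F=\sum_{i\ge0}2^{-i}Z_i$. \qed

For $k=1$ and $\theta_1=\|a\|_{\{1\}}/\|a\|_\emptyset$, the theorem gives $F$ with $\widehat F=a$ and $\|F\|_\infty^2\le\|a\|_\emptyset^2+\|a\|_{\{1\}}^2$. If $T$ is a bounded map from $A$ into a Hilbert space, Bessel's inequality for $T\circ F$ yields Haagerup's inequality [H2], which we need in \S4:
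\[ \sum\|Ta_j\|^2\le\|T\|^2\Big(\Big\|\sum a_j^*a_j\Big\|+\Big\|\sum a_ja_j^*\Big\|\Big). \tag{1.4}\]

\pf{Remark 1.4.} Take all $\theta_p=1$, and replace the Steinhaus variables by $k$ independent copies of a bounded orthonormal system which satisfies (1.3) with coefficients $\lambda$ and $\mu$ in front of the two terms on the right. The bounds in Lemma 1.2 become $(\lambda+\mu)^{|\alpha|}$ and $(\lambda+\mu)^{k-|\alpha|}$, so the proof gives $D=(\lambda+\mu)^{k/2}$. For random signs we can take $\lambda=1$, $\mu=2$. For the coordinates of a point uniformly distributed on the sphere of radius $\sqrt n$ in $\mathbb C^n$, we can take $\lambda=\mu=n/(n+1)$.

\section*{\S2. The value of $K_k$.}

Applied directly, Theorem 1.1 gives $K_k\le2^{k/2}$. The dependence on $k$ disappears because each norm of $u(a)$ is controlled by only four norms of $a$.

\stmt{Proposition 2.1.}{For every $\alpha\subset[k]$ and $m\ge1$,
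\[ \|u(a)\|_\alpha\le\Big(1+\frac1m\Big)\|u\|_m\max\big\{\|a\|_\emptyset,\ \|a\|_{\alpha^c},\ \|a\|_\alpha,\ \|a\|_{[k]}\big\}. \]}

\pf{Proof.} Assume that the maximum is $1$. Regard $a$ as a family $(a_{ij})$ with two indices $i\in I_{\alpha^c}$ and $j\in I_\alpha$. Its norms for the subsets $\emptyset,\{1\},\{2\},\{1,2\}$ are the four numbers in the maximum, in that order.

The corresponding norms of the family $(e_{pq})$ of matrix units of $M_m$ are $\sqrt m,\,1,\,m,\,\sqrt m$. Indeed, $\sum e_{qp}\otimes e_{pq}$ is unitary and $\sum e_{pq}\otimes e_{pq}$ is $m$ times a projection. All four norms are multiplicative under tensor products. Hence the family
\[ b_{(i,p),(j,q)}=m^{-1/2}\,e_{pq}\otimes a_{ij}\in M_m(A) \]
satisfies the hypothesis of Theorem 1.1 with two indices, $\theta_1=m^{-1/2}$ and $\theta_2=m^{1/2}$. Here $D=(m+1)/\sqrt m$.

Choose $F$ with $\widehat F=b$ and $\|F\|_\infty\le D$. The function $(\mathrm{id}\otimes u)\circ F$ has coefficients $(\mathrm{id}\otimes u)(b)$. By (1.2),
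\[ \sqrt m\,\|u(a)\|_\alpha=\|(\mathrm{id}\otimes u)(b)\|_{\{2\}}\le\|u\|_m\frac{m+1}{\sqrt m}. \]
\qed

The lower bound uses the operators of Haagerup and Itoh [HI]. We include their construction.

\stmt{Lemma 2.2.}{Let $n=2s+1$. There are a matrix algebra $\mathcal A$, elements $c_1,\dots,c_n\in\mathcal A$ and functionals $\gamma_1,\dots,\gamma_n\in\mathcal A^*$ such that
\[ \Big\|\sum c_j^*c_j\Big\|=\Big\|\sum c_jc_j^*\Big\|=s+1,\qquad\gamma_i(c_j)=\delta_{ij},\qquad\Big\|\sum z_j\gamma_j\Big\|=|z|\quad(z\in\mathbb C^n), \]
where $|z|$ is the Euclidean norm.}

\pf{Proof.} Let $\mathcal A$ be the algebra of operators on the exterior algebra of $\mathbb C^n$. Let $c(z)$ act as $w\mapsto z\wedge w$ in degree $s$ and as $0$ in the other degrees, and put $c_j=c(e_j)$. Evaluating on the usual basis, we see that $\sum c_j^*c_j$ is $n-s=s+1$ times the projection onto degree $s$. Likewise $\sum c_jc_j^*$ is $s+1$ times the projection onto degree $s+1$.

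If $|z|=1$, then $c(z)$ is unitarily equivalent to $c_1$, a partial isometry of rank $\nu=\binom{n-1}{s}$. Thus $\|c(z)\|_1=\nu|z|$ and $\tr c(z)^*c(z)=\nu|z|^2$ for all $z$. By polarization, $\tr c_i^*c_j=\nu\delta_{ij}$. Take $\gamma_j(x)=\nu^{-1}\tr(c_j^*x)$. \qed

\pf{Proof of Theorem 0.2.} Proposition 2.1 gives (0.2), and the case $m=1$ gives $K_k\le2$.

Conversely, define $u\colon\mathcal A\otimes\mathcal A\to M_n$ by $u(x)=\big((\gamma_i\otimes\gamma_j)(x)\big)_{i,j}$. For $z,w\in\mathbb C^n$, the functional $x\mapsto\langle u(x)z,w\rangle$ equals $(\sum\bar w_i\gamma_i)\otimes(\sum z_j\gamma_j)$, which has norm $|w||z|$. So $\|u\|=1$.

Let $a_{ij}=c_i\otimes c_j$. Each of the four matrices attached to $a$ is a tensor product of two rows or columns with entries $c_j$, so $[a]_{(2)}=s+1$. On the other hand $u(a_{ij})=e_{ij}$, so $\|u(a)\|_{\{2\}}=n$. Therefore $K_2\ge(2s+1)/(s+1)$ for every $s$, and $K_2\ge2$. Finally $K_k\ge K_2$ for $k>2$, since we may take $I_3,\dots,I_k$ to be single points. \qed

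\pf{Remark 2.3.} For $n\times n$ matrices $(a_{ij})$, the spherical variables of Remark 1.4 give (0.1) with constant $2n/(n+1)$. The example above shows that this value is attained for every odd $n$.

\section*{\S3. Steinhaus and Rademacher series in non-commutative $L_1$.}

\pf{Proof of Theorem 0.3.} The upper bound is [HP, Lemma 3.2 and Proposition 2.1]. For the lower bound, let $[a]_{(k)}\le1$, and let $F$ be given by Theorem 1.1 with all $\theta_p=1$. Then
\[ \Big|\sum\xi_J(a_J)\Big|=\Big|\E\Big(\sum\bar\ep_J\xi_J\Big)(F)\Big|\le2^{k/2}\,\E\Big\|\sum\bar\ep_J\xi_J\Big\| , \]
and $(\bar\ep_J)$ has the same distribution as $(\ep_J)$.

For optimality, use Lemma 2.2 and put $a_J=c_{j_1}\otimes\dots\otimes c_{j_k}$ and $\xi_J=\gamma_{j_1}\otimes\dots\otimes\gamma_{j_k}$. Then $[a]_{(k)}=(s+1)^{k/2}$ and $\sum\xi_J(a_J)=n^k$, while $\|\sum\ep_J\xi_J\|=n^{k/2}$ at every point. Hence the constant is at most $((s+1)/n)^{k/2}$, which tends to $2^{-k/2}$. \qed

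By Remark 1.4, the lower bound also holds for products of signs, with constant $3^{-k/2}$. The same example shows that for signs the constant cannot exceed $2^{-k/2}$.

We turn to Theorem 0.4. The proof applies a spectral gap estimate in the Hilbert--Schmidt norm $\|\cdot\|_2$, after a change of density chosen by a fixed point theorem. The first lemma adapts the proof of Szarek's inequality by Lata\l a and Oleszkiewicz [LO].

\stmt{Lemma 3.1.}{Let $b_1,\dots,b_n$ be Hermitian matrices. Then
\[ \sum\|b_j\|_2^2\le2\,\Big\|\E\Big|\sum r_jb_j\Big|\,\Big\|_2^2 . \]}

\pf{Proof.} For Hermitian $x$ and $y$, splitting into positive and negative parts gives $\tr(xy)\le\tr(|x||y|)$. Hence $\||x|-|y|\|_2\le\|x-y\|_2$.

Let $g(r)=|\sum r_jb_j|$ and $\sigma^2=\sum\|b_j\|_2^2$, so that $\E\|g\|_2^2=\sigma^2$. Let $\partial_jg(r)=\frac12(g(r)-g(r'))$, where $r'$ is $r$ with its $j$-th sign reversed. Then $\|\partial_jg\|_2\le\|b_j\|_2$ at every point. Since $g$ is even, its Walsh coefficients $g_S$ vanish when $|S|$ is odd. Therefore
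\[ \sigma^2\ge\sum_j\E\|\partial_jg\|_2^2=\sum_S|S|\,\|g_S\|_2^2\ge2\big(\sigma^2-\|\E g\|_2^2\big). \]
\qed

Let $d$ be a positive invertible matrix, and let $L_d,R_d$ be left and right multiplication by $d$ on the Hilbert--Schmidt space. Put $S_d=(L_d^2+R_d^2)^{1/2}$. This operator is positive and invertible, and it depends continuously on $d$. In a basis of eigenvectors of $d$, with eigenvalues $d_p$, it multiplies the $(p,q)$ entry by $(d_p^2+d_q^2)^{1/2}$. So $S_d$ and $S_d^{-1}$ preserve Hermitian matrices, and
\[ \|S_da\|_2^2=\tr\big(d^2(a^*a+aa^*)\big). \tag{3.1}\]
The next lemma compares two matrix means through a positive definite kernel, following the method of Hiai and Kosaki [HK].

\stmt{Lemma 3.2.}{For every Hermitian $b$ we have $\sqrt2\,\tr(d|b|)\le\|S_db\|_1$.}

\pf{Proof.} Put
\[ w_{pq}=\frac{2d_pd_q}{(d_p+d_q)^2},\qquad \kappa_{pq}=\frac{d_p+d_q}{\sqrt{2(d_p^2+d_q^2)}}=\frac1{\sqrt2}(1-w_{pq})^{-1/2}. \]
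The matrix $(w_{pq})$ is positive semidefinite, because $(d_p+d_q)^{-2}=\int_0^\infty te^{-td_p}e^{-td_q}\,dt$. Its entries lie in $(0,\frac12]$, and $(1-w)^{-1/2}$ has positive Taylor coefficients. By Schur's product theorem, $(\kappa_{pq})$ is positive semidefinite. Its diagonal entries equal $1$, so entrywise multiplication by $\kappa$ is a contraction for the trace norm.

This multiplication sends $S_db$ to $(db+bd)/\sqrt2$. With $v=\operatorname{sign}(b)$ we conclude that
\[ 2\tr(d|b|)=\tr\big(v(db+bd)\big)\le\|db+bd\|_1\le\sqrt2\,\|S_db\|_1 . \]
\qed

\pf{Proof of Theorem 0.4.} We must show that
\[ \operatorname{Re}\sum\tr(a_j\xi_j)\le\sqrt2\ \E\Big\|\sum r_j\xi_j\Big\|_1\qquad\text{whenever }[a]_{(1)}\le1 . \tag{3.2}\]
By finite rank approximation of the $\xi_j$ and compression of the $a_j$, we may assume that all these operators are matrices. Replacing $\xi_j$ and $a_j$ by
\[ \begin{pmatrix}0&\xi_j\\ \xi_j^*&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&a_j^*\\ a_j&0\end{pmatrix} \]
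doubles both sides of (3.2) and preserves $[a]_{(1)}$. So we may assume that they are Hermitian, and that the $\xi_j$ are not all zero.

Fix $\delta>0$. For $h$ in the compact convex set $\mathcal K=\{h\ge0:\|h\|_2\le1\}$, define
\[ d=h+\delta1,\qquad b_j=S_d^{-1}\xi_j,\qquad f=\E\Big|\sum r_jb_j\Big| . \]
The matrix $f$ is positive and non-zero, so $h\mapsto f/\|f\|_2$ is a continuous map of $\mathcal K$ into itself. By Brouwer's theorem it has a fixed point. For this choice of $h$ we have $\tr(df)\ge\tr(hf)=\|f\|_2$. Lemmas 3.2 and 3.1 now give
\[ \E\Big\|\sum r_j\xi_j\Big\|_1\ge\sqrt2\,\tr(df)\ge\sqrt2\,\|f\|_2\ge\Big(\sum\|b_j\|_2^2\Big)^{1/2}. \]
On the other hand $\tr(a_j\xi_j)=\tr\big((S_da_j)b_j\big)$, and $\sum\|S_da_j\|_2^2\le2\|d\|_2^2$ by (3.1). Thus
\[ \Big|\sum\tr(a_j\xi_j)\Big|\le\sqrt2\,\|d\|_2\Big(\sum\|b_j\|_2^2\Big)^{1/2}\le\sqrt2\,\big(1+\delta\|1\|_2\big)\,\E\Big\|\sum r_j\xi_j\Big\|_1 . \]
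Letting $\delta\to0$ proves (3.2). Equality holds in the theorem for the scalars $\xi_1=\xi_2=1$. \qed

\pf{Remark 3.3.} Replace each $\xi_j$ by $m$ copies of $m^{-1/2}\xi_j$, and likewise each $a_j$, and let $m\to\infty$. By the central limit theorem, Theorem 0.4 also holds for standard real Gaussian variables. The constant is again best possible, by Lemma 2.2.

\section*{\S4. Complements: bounded projections.}

Until the proof of Theorem 0.5, $N\subset M$ are von Neumann algebras with the same unit, and $N$ is of type II$_1$ with a faithful normal tracial state $\tau$. We write $\|x\|_2=\tau(x^*x)^{1/2}$ on $N$.

Inequality (1.4) involves the sum of a column term and a row term. The key point is that, for a suitably averaged projection, either term suffices.

\stmt{Lemma 4.1.}{Let $P\colon M\to N$ be a projection of norm $K$. There is a projection $Q\colon M\to N$ such that, for all finite families $(x_i)$ in $M$,
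\[ \sum\|Qx_i\|_2^2\le K^2\min\Big\{\Big\|\sum x_i^*x_i\Big\|,\ \Big\|\sum x_ix_i^*\Big\|\Big\}. \]}

\pf{Proof.} For each $m$, the algebra $N$ contains a unital copy of $M_m$, with matrix units $e_{pq}$ and compact unitary group $G$. Averaging as in [HP, Proposition 4.4], put
\[ P_m(x)=\int_G\int_Gv^*P(vxw)w^*\,dv\,dw . \]
This is an $M_m$-bimodule projection onto $N$ of norm at most $K$.

Define $T\colon M\to L_2(N,\tau)$ by $T(x)=e_{11}P_m(x)$. Since $\tau(e_{11})=1/m$, we have $\|T\|^2\le K^2/m$. The elements $y_{ip}=e_{1p}x_i$ satisfy $T(y_{ip})=e_{1p}P_m(x_i)$. Hence
\[ \sum_{i,p}\|Ty_{ip}\|_2^2=\sum_i\|P_mx_i\|_2^2,\qquad\sum_{i,p}y_{ip}^*y_{ip}=\sum_ix_i^*x_i,\qquad\Big\|\sum_{i,p}y_{ip}y_{ip}^*\Big\|\le m\Big\|\sum_ix_ix_i^*\Big\| . \]
Applying (1.4) to $T$ and $(y_{ip})$, we obtain
\[ \sum\|P_mx_i\|_2^2\le K^2\Big(\frac1m\Big\|\sum x_i^*x_i\Big\|+\Big\|\sum x_ix_i^*\Big\|\Big). \]
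The map $x\mapsto P_m(x)e_{11}$ and the elements $x_ie_{p1}$ give the same inequality with the factor $1/m$ on the other term.

Let $Q(x)$ be the weak$^*$ limit of $P_m(x)$ along a fixed free ultrafilter. Then $Q$ is a projection onto $N$. Both estimates pass to the limit, because $\|\cdot\|_2$ is weak$^*$ lower semicontinuous. \qed

By the usual Hahn--Banach argument (see e.g.\ [P1]), there are states $\varphi,\psi$ on $M$ with $\|Qx\|_2^2\le K^2\varphi(x^*x)$ and $\|Qx\|_2^2\le K^2\psi(xx^*)$. With $\omega=K^2(\varphi+\psi)$ this gives
\[ \|Qx\|_2^2\le\min\{\omega(x^*x),\ \omega(xx^*)\}\qquad(x\in M). \tag{4.1}\]

Represent $M^{**}$ in standard form [H1] on a Hilbert space $\mathcal H$, with conjugation $\mathcal J$. Write $\zeta x=\mathcal Jx^*\mathcal J\zeta$ for the right action, which commutes with the left one. Let $\xi$ be the vector in the positive cone which represents $\omega$. Then $\|x\xi\|^2=\omega(x^*x)$ and $\|\xi x\|^2=\omega(xx^*)$. The passage from (4.1) to a geometric mean of these two forms is the idea of Pisier's interpolation proof in [P3]. The following version is enough for us.

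\stmt{Lemma 4.2.}{For every $x\in M$ we have $\|Qx\|_2^2\le2\langle x\xi,\xi x\rangle$.}

\pf{Proof.} By (4.1) there are contractions $V,W\colon\mathcal H\to L_2(N,\tau)$ with $V(x\xi)=Qx=W(\xi x)$ for $x\in M$. Since $M$ is strong$^*$ dense in $M^{**}$, the identity $V(x\xi)=W(\xi x)$ holds for all $x\in M^{**}$.

Let $s\in M^{**}$ be the support of $\omega$, so that $s\xi=\xi s=\xi$. By [H1], the algebra $sM^{**}s$ is in standard form on $s\mathcal Hs$, and $\xi$ is cyclic and separating there. Its modular operator $\Delta$ satisfies $\Delta^{1/2}y\xi=\xi y$ for $y\in sM^{**}s$. These vectors $y\xi$ form a core for $\Delta^{1/2}$, so $V=W\Delta^{1/2}$ on the domain of $\Delta^{1/2}$.

Let $x\in M$ and $\zeta=sx\xi=sxs\,\xi$. Since $V((1-s)x\xi)=W(\xi(1-s)x)=0$, we have $Qx=V\zeta$. Let $e$ be the spectral projection of $\Delta$ for $(1,\infty)$. Then
\[ \|V\zeta\|\le\|e\zeta\|+\|\Delta^{1/2}(1-e)\zeta\| , \]
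and therefore
\[ \|Qx\|_2^2\le2\langle\min(1,\Delta)\zeta,\zeta\rangle\le2\langle\zeta,\Delta^{1/2}\zeta\rangle=2\langle sx\xi,\xi xs\rangle=2\langle x\xi,\xi x\rangle . \]
\qed

\stmt{Proposition 4.3.}{If there is a bounded projection from $M$ onto $N$, there is a unital completely positive one.}

\pf{Proof.} Let $x\in N$ and let $v,w$ be unitaries of $N$. Apply Lemma 4.2 to $v^*xw$, which is fixed by $Q$. This gives
\[ \|x\|_2^2\le2\big\langle x(w\xi w^*),(v\xi v^*)x\big\rangle . \]
Let $\mathcal C\subset\mathcal H$ be the closed convex hull of the vectors $w\xi w^*$. It follows that $\|x\|_2^2\le2\langle x\eta_1,\eta_2x\rangle$ for all $\eta_1,\eta_2\in\mathcal C$.

Let $\eta$ be the unique vector of least norm in $\mathcal C$. Uniqueness gives $w\eta w^*=\eta$ for all unitaries $w\in N$. Hence
\[ x\eta=\eta x\quad\text{and}\quad\|x\|_2^2\le2\|x\eta\|^2\qquad(x\in N). \]
The subspace $\overline{N\eta}$ thus reduces both the left and the right action of $N$. Define a bounded operator $R\colon\mathcal H\to L_2(N,\tau)$ by $R(x\eta)=x$ for $x\in N$, and $R=0$ on $(N\eta)^\perp$. It intertwines both actions of $N$ and has dense range. So the polar part $U\colon L_2(N,\tau)\to\mathcal H$ of $R^*$ is an isometry which intertwines both actions.

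For $y\in M$, the operator $U^*yU$ commutes with the right action of $N$ on $L_2(N,\tau)$, and so belongs to $N$. For $y\in N$ it equals $y$. The map $y\mapsto U^*yU$ is the required projection. \qed

\pf{Proof of Theorem 0.5.} Now let $N$ be arbitrary, and let $P\colon M\to N$ be a bounded projection. Write the unit of $N$ as a sum of orthogonal central projections $p_i$ of $N$, such that each $p_iN$ is of type I, or properly infinite, or of type II$_1$ with a faithful normal tracial state. The map $x\mapsto p_iP(x)$ is a bounded projection from $p_iMp_i$ onto $p_iN$. If $E_i$ are contractive projections between these algebras, then $x\mapsto\sum E_i(p_ixp_i)$ is a contractive projection from $M$ onto $N$. So we may treat the three cases separately.

Algebras of type I are injective, and the II$_1$ case is Proposition 4.3.

The properly infinite case is known, and we recall the argument. For each $m$ choose a row $S=(s_1,\dots,s_m)$ of isometries in $N$ with orthogonal ranges. Then $X\mapsto S^*P(SXS^*)S$ is a projection from $M_m(M)$ onto $M_m(N)$ of norm at most $\|P\|$. Averaging over the scalar unitary matrices on both sides turns it into $\mathrm{id}\otimes P_m$, where $P_m\colon M\to N$ is a projection with $\|P_m\|_m\le\|P\|$. A pointwise weak$^*$ limit of the $P_m$ along a free ultrafilter is a completely bounded projection onto $N$. We conclude by the theorem of Christensen and Sinclair [CS2] (see also [P3, P4]): if a von Neumann subalgebra of a von Neumann algebra is the range of a completely bounded projection, then it is the range of a contractive one. \qed

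\end{document}
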